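\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mode}{\mathbin{\mathrm{mod}^*}}
\newcommand{\F}{\mathcal F}
\newcommand{\Lq}{\mathcal L}
\newcommand{\Nz}{\mathcal N}
\newcommand{\M}{\mathfrak M}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}

\title{A large sieve equality on the primes\\ and the zeros of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove unconditionally that more than $93.22\%$ of the zeros of height at most $T$ of the primitive Dirichlet $L$-functions of conductor at most $Q$ are simple and lie on the critical line, for any $1\le T\le Q^{o(1)}$. This proportion was known under the Generalized Riemann Hypothesis, while the unconditional record was $81.1\%$. The main tool is an asymptotic equality for the large sieve, valid for \emph{arbitrary} coefficients on the primes of an interval of length $N\le Q^{2-\ve}$. It shows that the optimal constant in the large sieve inequality for such coefficients is asymptotic to the number of characters. It also answers, for these coefficients, a question of O.~Ramar\'e on lower bounds.
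\end{abstract}

\section{Introduction and results}

\subsubsection*{Main consequence}
Let $\vp=(\vp_n)$ be a complex sequence supported in an interval of length $N$, and put $S(\vp,\alpha)=\sum_n\vp_ne(n\alpha)$. Let $\F$ be the set of primitive Dirichlet characters of conductor at most $Q$. We study the two forms
\[
V^+(\vp,Q)=\sum_{q\le Q}\sum_{a\mode q}|S(\vp,a/q)|^2,
\qquad
V^\times(\vp,Q)=\sum_{\chi\in\F}\Bigl|\sum_n\vp_n\chi(n)\Bigr|^2 .
\]
They have respectively $F^+\sim3Q^2/\pi^2$ and $F^\times=|\F|\sim18Q^2/\pi^4$ terms. The large sieve inequality bounds them at the cost of a constant factor. Theorems~\ref{resolution}, \ref{primes} and~\ref{pair} remove this loss and lead to the following result.

Let $\Nz(T,\chi)$ be the number of non-trivial zeros $\rho=\beta+i\gamma$ of $L(s,\chi)$ with $|\gamma|\le T$, counted with multiplicity. Let $\Nz_0^s(T,\chi)$ count those that are simple and satisfy $\beta=1/2$, and let $\Nz_d(T,\chi)$ count the distinct ones.

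\begin{thm}\label{main}
Let $T=T(Q)\ge1$ satisfy $\log T=o(\log Q)$. Then
\[
\liminf_{Q\to\infty}\frac{\sum_{\chi\in\F}\Nz_0^s(T,\chi)}{\sum_{\chi\in\F}\Nz(T,\chi)}
\ \ge\ C_0=\frac43-\frac14\cot\frac12+\frac1{12\sqrt3}\tan\frac{\sqrt3}2=0.93228\ldots
\]
With $\Nz_d$ in place of $\Nz_0^s$, the lower bound becomes $(1+C_0)/2=0.96614\ldots$
\end{thm}

Under the Generalized Riemann Hypothesis (GRH), the constant $C_0$ is due to K.~Sono \cite{Sono16}, who optimized the proportion $11/12$ of V.~Chandee, Y.~Lee, S.-C.~Liu \& M.~Radziwi\l\l{} \cite{CLLR}. The best unconditional values we know of are $0.811$ and $0.905$. They are stated by L.~Alp\"oge \& R.~Furman in \cite[Remark 7.2]{AF}, for smoothly weighted conductors and for $T$ a power of $\log Q$. Note that $T=1$ is allowed in Theorem~\ref{main}.

The proof has four steps.
\begin{itemize}
\item By counting lattice points, we show that the large sieve measures the $L^2$-mass of $S(\vp,\cdot)$ on the minor arcs, up to the mass carried by a thin transition zone.
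\item For sequences on the primes, this zone carries almost no mass. What remains is the diagonal term \emph{minus} a sum of squares over characters of small conductor.
\item We keep the principal character in this sum of squares and discard all the others. This gives the conjectured pair correlation of zeros as an upper bound, with Fourier support in $(-2,2)$.
\item The rank--trace inequality of \cite{AF} needs only such an upper bound, and we apply it after removing a few characters.
\end{itemize}

\subsubsection*{What an equality can look like}
O.~Ramar\'e asks in \cite{Ramare} whether
\begin{equation}\label{question}
\sum_{Q<q\le2Q}\sum_{a\mode q}|S(\vp,a/q)|^2\gg N\|\vp\|_2^2
\qquad\text{when } Q\ge N^{1/2+\ve}.
\end{equation}
This cannot hold for all sequences. If $\vp_n=g(n/N)$ with $g$ smooth and supported in $(0,1)$, then each $S(\vp,a/q)$ above is $O_j(N(Q/N)^j)$ for every $j$, which is negligible for $Q\le N^{1-\ve}$. An equality must therefore contain a negative term as large as the diagonal one. The first two steps identify this term.

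\subsubsection*{First step: a resolution of the identity}
Put $\Lq=\log Q$. We attach to each real $\alpha$ the number
\begin{equation}\label{defy}
y(\alpha)=\Bigl(\min_{h\ge1}\max\bigl(h/N,\|h\alpha\|\bigr)\Bigr)^{-1}.
\end{equation}
Dirichlet's theorem shows that $\sqrt N\le y(\alpha)\le N$. We also introduce
\begin{equation}\label{defB}
B^\times(\vp,Q)=\sum_{m,n}\vp_m\overline{\vp_n}\sum_{\substack{cd\le Q\\ d\mid m-n}}\mu(c)\phi(d),
\end{equation}
which equals $V^\times(\vp,Q)$ when $\vp$ is supported on integers with no prime factor up to $Q$.

\begin{thm}\label{resolution}
For $N,Q\ge2$ and any sequence $\vp$ supported in an interval of length $N$,
\begin{multline*}
V^+(\vp,Q)=F^+\int_{\substack{0\le\alpha\le1\\ y(\alpha)\le Q}}|S(\vp,\alpha)|^2d\alpha\\
+O\biggl(N\|\vp\|_2^2+Q^2\int_0^1\min\Bigl(1,\frac{y(\alpha)\Lq^2}{Q},\frac{Q}{y(\alpha)}\Bigr)|S(\vp,\alpha)|^2d\alpha\biggr).
\end{multline*}
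The same holds with $B^\times$ and $F^\times$ in place of $V^+$ and $F^+$.
\end{thm}

Divide the error term by $Q^2$ and integrate it against $dQ/Q$ over $[\sqrt N,N^2]$. The result is $O(\|\vp\|_2^2\log\log3N)$. So for every sequence the error term is negligible for almost all $Q$ in this range, on the logarithmic scale.

\subsubsection*{Second step: an equality on the primes}
On the primes there is no exceptional $Q$. Write $\langle\beta\rangle=\max(1/N,|\beta|)$ and
\begin{equation}\label{defD}
\begin{gathered}
S_\psi(\beta)=\sum_{p>\sqrt N}\vp_p\psi(p)e(p\beta),\\
D(\vp,Y)=\sum_{k\ge1}\sum_{\psi\mode k}\int_\R\log^+\Bigl(\frac1{kY\langle\beta\rangle}\Bigr)|S_\psi(\beta)|^2d\beta .
\end{gathered}
\end{equation}
Only conductors $k<N/Y$ contribute to $D(\vp,Y)$.

\begin{thm}\label{primes}
Let $Q$ be large and $Q\le N\le Q^2\Lq^{-10}$, and put $\eta=(\log\Lq)^3/\log(Q^2/N)$. For any sequence $\vp$ supported on the primes of an interval of length $N$,
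\begin{align*}
V^+(\vp,Q)&=F^+\bigl(\|\vp\|_2^2-D(\vp,Q)+O(\eta\|\vp\|_2^2)\bigr),\\
V^\times(\vp,Q)&=F^\times\bigl(\|\vp\|_2^2-D(\vp,Q)+O(\eta\|\vp\|_2^2)\bigr)-\sum_pF_p|\vp_p|^2,
\end{align*}
where $F_p\le Q^2/p$ is the number of $\chi\in\F$ whose conductor is divisible by $p$. Moreover
\begin{equation}\label{sizeD}
0\le D(\vp,Q)\le\frac{2\log(N/Q)}{\log(N/2)}\|\vp\|_2^2 .
\end{equation}
\end{thm}

\subsubsection*{Third step: pair correlation from above}
Fix $\kappa\ge0$. Let $T=T(Q)\ge1$ satisfy $\log T/\log Q\to\kappa$, and put
\begin{equation}\label{param}
\lambda=\frac{2+\kappa}{1+\kappa},\qquad \ell=\log(QT),\qquad M=\frac{T\ell}\pi .
\end{equation}
We call $f$ a \emph{profile} if it is even, bounded, measurable and non-negative, with $\int f=1$. We set $z_\rho=(\rho-\frac12)/i$ and
\[
Z_\chi(x)=\sum_\rho\omega(z_\rho)e^{ixz_\rho}.
\]
The sum runs over the non-trivial zeros of $L(s,\chi)$. The entire function $\omega$, defined at \eqref{defomega}, depends on a small parameter $\delta$ and imitates the indicator function of $[-(1-\delta)T,(1-\delta)T]$.

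\begin{thm}\label{pair}
Let $f$ be a profile supported in $[-\lambda'/2,\lambda'/2]$ with $\lambda'<\lambda$, and let $W=f*f$. For every small enough fixed $\delta>0$,
\[
\frac1{|\F|M}\sum_{\substack{\chi\in\F\\ \chi\ne1}}\int_\R|Z_\chi(u\ell)|^2W(u)du
\le W(0)+\int_\R\min(|u|,1)W(u)du+O_f(\delta)+o(1).
\]
\end{thm}

The two main terms are those predicted by H.L.~Montgomery's conjecture \cite{Mont73}.

\subsubsection*{Fourth step: zeros of any height}
For a profile $f$, define
\[
J(f)=\int f(u)^2du-\iint(1-|u-u'|)_+f(u)f(u')\,du\,du'.
\]

\begin{thm}\label{general}
In the notation \eqref{param}, let $f$ be a profile supported in $[-\lambda/2,\lambda/2]$. Then
\[
\liminf_{Q\to\infty}\frac{\sum_{\chi\in\F}\Nz_0^s(T,\chi)}{\sum_{\chi\in\F}\Nz(T,\chi)}\ge1-J(f),
\qquad
\liminf_{Q\to\infty}\frac{\sum_{\chi\in\F}\Nz_d(T,\chi)}{\sum_{\chi\in\F}\Nz(T,\chi)}\ge1-\frac{J(f)}2 .
\]
In particular, the first limit is at least $1-\dfrac{(1+\kappa)^2}{3(2+\kappa)^2}$.
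\end{thm}

\subsubsection*{Arithmetical consequences}
\begin{cor}\label{sharp}
Fix $\ve\in(0,1)$. Let $\vp$ be supported on the primes of an interval of length $N\le Q^{2-\ve}$. As $Q\to\infty$, we have uniformly
\[
\sum_{\chi\in\F}\Bigl|\sum_p\vp_p\chi(p)\Bigr|^2\le(1+o(1))\,|\F|\,\|\vp\|_2^2,
\qquad
\sum_{Q<q\le2Q}\sum_{a\mode q}|S(\vp,a/q)|^2\gg_\ve Q^2\|\vp\|_2^2 .
\]
\end{cor}

The first bound is optimal, as a sequence supported on one prime $p>Q$ shows. The second one proves \eqref{question} for sequences on the primes.

\begin{cor}\label{variance}
Fix $\ve\in(0,1)$. For $Q\le x\le Q^{2-\ve}$ we have
\[
x\log\frac{Q^2}x-o(x\log Q)\le\frac1{|\F|}\sum_{\chi\in\F}\Bigl|\sum_{p\le x}\chi(p)\log p\Bigr|^2\le(1+o(1))\,x\log Q .
\]
\end{cor}

\subsection*{Notation}
The letter $p$ denotes a prime, $\phi$ is Euler's function, $\tau$ is the divisor function and $e(t)=e^{2\pi it}$. We write $\|t\|$ for the distance from $t$ to $\Z$, and $t_+=\max(t,0)$, $\log^+t=(\log t)_+$, $\|\vp\|_2^2=\sum|\vp_n|^2$, $\hat g(\beta)=\int g(t)e(-t\beta)dt$. The condition $a\mode q$ refers to reduced classes and $\psi\mode k$ to primitive characters. The trivial character $1$ is primitive of conductor $1$.

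\section{Related works}

\subsubsection*{Large sieve equalities}
Our starting point is \cite{Ramare}, where a smoothed form of $V^+$ is expressed through major arcs and is resolved spectrally for $Q\ge N^{7/8}$. It is also observed there that the error term improves on the primes. Theorem~\ref{resolution} says nothing precise inside the transition zone, which is where the operators of \cite{Ramare} act. In return it has content down to $Q=\sqrt N(\log N)^{O(1)}$. At $Q\asymp\sqrt N$ the picture changes, since the eigenvalues then have a non-degenerate limiting distribution, by a theorem of F.~Boca \& M.~Radziwi\l\l{} \cite{BR}.

For characters, B.~Conrey, H.~Iwaniec \& K.~Soundararajan \cite{CISals} obtain an asymptotic formula for general coefficients when $N\le Q^{1-\ve}$. They reach $N\le Q^{2-\ve}$ for coefficients built from $L$-functions of degree at most~$3$, by proving that the characters of small conductor contribute little. We never estimate that contribution in the proof of Theorem~\ref{main}. We only use its sign.

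A.~Harper \& K.~Soundararajan \cite{HS} bound the variance of a sequence in arithmetic progressions from below by a minor arc integral. The factor $\log(Q^2/x)$ of Corollary~\ref{variance} appears in their work. Our passage from major arcs to characters is that of E.~Bombieri \& H.~Davenport \cite{BD}.

\subsubsection*{Zeros under GRH}
The pair correlation of zeros on average over characters was first studied by A.~\"Ozl\"uk \cite{Ozluk}. For primitive characters it is evaluated on $(-2,2)$ in \cite{CLLR}, together with a smoothed form of the mean value in Corollary~\ref{variance}. A.~Chirre, F.~Gon\c calves \& D.~de Laat \cite{CGL} raise the proportion of simple zeros from $C_0$ to $0.9350$ by using test functions of unbounded support. We do not make this last refinement unconditional.

\subsubsection*{Zeros without GRH}
Levinson's method gives $56\%$ of simple critical zeros in this family \cite{CIScrit}, and about $60\%$ after the refinements of \cite{Sono25}. An unconditional form of Montgomery's theorem for $\zeta$ is in \cite{BGST}. The way to deduce simple critical zeros from it was found in \cite{AF}, where the argument is credited to the AI system Claude, and it was simplified by Y.~Lamzouri \cite{Lamzouri}. Lemma~\ref{rank} and the way we apply it come from these two papers. Z.~Hua \& X.~Yang \cite{HY} carry this method to low heights for a single prime modulus. The value $0.811$ in \cite{AF} comes from a Fourier support of $3/2$. Our contribution is the inequality that gives the full support~$2$ with the conjectured constant.

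\part{A large sieve equality}

\section{Large sieve ingredients}

We use the large sieve inequality \cite[Theorems 7.11 and 7.13]{IK} in the form
\begin{equation}\label{LS}
V^+(\vp,Q)+V^\times(\vp,Q)\ll(N+Q^2)\|\vp\|_2^2 .
\end{equation}
To treat $V^+$ and $B^\times$ together, let $g(d)=1$ in the first case and $g(d)=\phi(d)/d$ in the second. In both cases $g(d)=\sum_{j\mid d}\tilde g(j)$ with $|\tilde g(j)|\le1/j$. By M\"obius inversion and orthogonality, the form under study is
\begin{equation}\label{Bg}
B(\vp)=\sum_{cd\le Q}\mu(c)g(d)\sum_{b\bmod d}|S(\vp,b/d)|^2 .
\end{equation}
The corresponding number $F=F^+$ or $F^\times$ is
\begin{equation}\label{Fg}
F=\sum_{cd\le Q}\mu(c)g(d)d=\frac{\mathfrak c}2Q^2+O(Q\Lq^2),
\qquad \mathfrak c=\sum_{c,j\ge1}\frac{\mu(c)\tilde g(j)}{c^2j}.
\end{equation}

\begin{lem}\label{weights}
For every $q\le Q$, the total weight $w(q)=\sum_{cd\le Q,\,q\mid d}\mu(c)g(d)$ that \eqref{Bg} gives to a reduced fraction of denominator $q$ satisfies $|w(q)|\le1$.
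\end{lem}

\begin{proof}
Recall that $\sum_{cn\le X}\mu(c)=1$ for $X\ge1$. Hence $w(q)=1$ when $g=1$. In the other case we have $g(qn)=g(q)\sum_{j\mid n,\,(j,q)=1}\mu(j)/j$, so that
\[
w(q)=\frac{\phi(q)}q\sum_{\substack{j\le X\\ (j,q)=1}}\frac{\mu(j)}j,\qquad X=\lfloor Q/q\rfloor .
\]
The last sum is classically at most $1$ in absolute value. Indeed, $\sum_{j\le X,\,(j,q)=1}\mu(j)\lfloor X/j\rfloor$ counts the $n\le X$ all of whose prime factors divide $q$. Removing the integer parts costs at most the number of $j\in(1,X]$ prime to $q$. These two sets are disjoint subsets of $\{1,\dots,X\}$.
\end{proof}

\begin{lem}\label{lattice}
Let $\Gamma\subset\R^2$ be a lattice of covolume $\mathfrak d$ whose non-zero vectors have sup-norm at least $\theta$. Let $\mathcal T\subset[-R,R]^2$ be a convex set that does not contain $0$. Then
\[
|\Gamma\cap\mathcal T|=\operatorname{area}(\mathcal T)/\mathfrak d+O(R/\theta).
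\]
\end{lem}

\begin{proof}
The two vectors of a reduced basis of $\Gamma$ have length at least $\theta$ and make an angle between $\pi/3$ and $2\pi/3$. Thus $\mathfrak d\gg\theta^2$, and the linear map sending this basis to the standard one has norm $O(1/\theta)$. If $R<\theta$, the count is zero and the main term is $O(R^2/\theta^2)$. If $R\ge\theta$, the image of $\mathcal T$ is convex with perimeter $O(R/\theta)$, and its number of integer points is its area plus $O(1+R/\theta)$.
\end{proof}

\section{Proof of Theorem~\ref{resolution}}

Fix an even Schwartz function $K$ such that $\hat K=1$ on $[-1,1]$. The trigonometric polynomial $|S(\vp,\cdot)|^2$ has degree at most $N$, so convolution with $NK(N\,\cdot)$ leaves it unchanged. Writing $K(t)=-\int_{|t|}^\infty K'(u)du$, we obtain
\begin{equation}\label{symbol}
\boxed{\ B(\vp)=\int_0^1|S(\vp,\alpha)|^2\sigma(\alpha)d\alpha,
\qquad \sigma(\alpha)=-N\int_0^\infty K'(u)\,\mathcal C(\alpha,u)\,du,\ }
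\end{equation}
where $\mathcal C(\alpha,u)$ is the sum of $w(q)$ over the reduced fractions $a/q\in\R$ with $q\le Q$ and $|\alpha-a/q|\le u/N$. We estimate $\sigma(\alpha)$ in three ways, and write $y=y(\alpha)$.

\subsection{A uniform bound}
The fractions are $Q^{-2}$-spaced. By Lemma~\ref{weights} we have $|\mathcal C(\alpha,u)|\le1+2uQ^2/N$, and therefore
\begin{equation}\label{s1}
\sigma(\alpha)\ll N+Q^2 .
\end{equation}

\subsection{The major arcs}
Assume that $y\ge2Q$. There are integers $b$ and $1\le h\le N/y$ with $|\alpha-b/h|\le1/(hy)$. Any fraction $a/q\ne b/h$ with $q\le Q$ satisfies
\[
\Bigl|\alpha-\frac aq\Bigr|\ge\frac1{hQ}-\frac1{hy}\ge\frac1{2hQ}\ge\frac y{2QN}.
\]
Hence $|\mathcal C(\alpha,u)|\le1$ for $u<y/(2Q)$. For larger $u$ we use the spacing bound and the decay of $K'$. This gives
\begin{equation}\label{s2}
\sigma(\alpha)\ll N+Q^3/y .
\end{equation}
By \eqref{s1}, this also holds for $Q<y<2Q$.

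\subsection{The minor arcs}
By the definition of $w$,
\[
\mathcal C(\alpha,u)=\sum_{cj\le Q}\mu(c)\tilde g(j)\,
\#\bigl\{(d,b)\in j\Z\times\Z:\ 0<d\le Q/c,\ |d\alpha-b|\le ud/N\bigr\}.
\]
For $(d,b)\in j\Z\times\Z$, the points $(d/N,d\alpha-b)$ form a lattice of covolume $j/N$. By \eqref{defy}, its non-zero vectors have sup-norm at least $1/y$. We are counting those that lie in the triangle $\{(s,t):0<s\le Q/(cN),\ |t|\le us\}$. Lemma~\ref{lattice} shows that their number is
\[
\frac{uQ^2}{c^2jN}+O\Bigl((1+u)\frac{Qy}{cN}\Bigr).
\]
Summing over $c$ and $j$, we get $N\mathcal C(\alpha,u)=\mathfrak cuQ^2+O((1+u)Qy\Lq^2)$. Since $-\int_0^\infty2uK'(u)du=\hat K(0)=1$, formula \eqref{Fg} yields
\begin{equation}\label{s3}
\sigma(\alpha)=F+O(Qy\Lq^2).
\end{equation}

We insert in \eqref{symbol} the estimates \eqref{s1} and \eqref{s3} where $y\le Q$, and the estimate \eqref{s2} where $y>Q$. Theorem~\ref{resolution} follows. \qed

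\section{The case of primes. Proof of Theorem~\ref{primes}}

In Subsections~\ref{copr}--\ref{concl}, the sequence $\vp$ and the parameters are those of Theorem~\ref{primes}. In particular $\sqrt N\le Q\Lq^{-5}$ and $1/\Lq\ll\eta$.

\subsection{Removing the coprimality conditions}\label{copr}

\begin{lem}\label{coprime}
We have $V^\times(\vp,Q)=B^\times(\vp,Q)-\sum_pF_p|\vp_p|^2+O(Q^2\Lq^{-3}\|\vp\|_2^2)$.
\end{lem}

\begin{proof}
The sum $\sum_{\chi\mode q}\chi(m)\overline{\chi}(n)$ equals $\sum_{cd=q,\,d\mid m-n}\mu(c)\phi(d)$ if $(mn,q)=1$, and it vanishes otherwise. The diagonal entries of $B^\times-V^\times$ are therefore the numbers $F_p$, and $F_p\le\sum_{q\le Q,\,p\mid q}q\le Q^2/p$.

Let $p\ne p'$. Every divisor $d$ of $p-p'$ is prime to $pp'$. The entry $(p,p')$ of $B^\times-V^\times$ thus comes from the terms with $(c,pp')>1$, and it is at most $\tau(|p-p'|)Q(1/p+1/p')$ in absolute value. By Cauchy's inequality, these entries contribute
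\[
\ll Q\sum_p\frac{|\vp_p|}p\,\|\vp\|_2\Bigl(\sum_{n\le N}\tau(n)^2\Bigr)^{1/2}\ll Q\sqrt N\Lq^{3/2}\|\vp\|_2^2 .\qedhere
\]
\end{proof}

\subsection{The mass of the major arcs}
For $Y\ge\sqrt{2N}$, let $\M(Y)=\{\alpha\in\R/\Z:y(\alpha)>Y\}$. This set is the union of the arcs
\begin{equation}\label{arcs}
\{b/h+\beta:\ |\beta|<1/(hY)\},\qquad h<N/Y,\quad b\mode h .
\end{equation}
These arcs are disjoint, because any two of the denominators satisfy $h+h'\le Y$. We put
\[
\nu(\vp,Y)=\int_{\M(Y)}|S(\vp,\alpha)|^2d\alpha,
\qquad
G_k(X)=\frac k{\phi(k)}\sum_{\substack{r<X\\ (r,k)=1}}\frac{\mu^2(r)}{\phi(r)} .
\]

\begin{lem}\label{Gk}
For $X>1$ and $k\le Q$, we have $\log X\le G_k(X)\le\log X+O((\log\Lq)^3)$.
\end{lem}

\begin{proof}
The lower bound is the classical chain $G_k(X)\ge G_1(X)\ge\sum_{r<X}1/r\ge\log X$.

For the upper bound, write $1_{(r,k)=1}\mu^2(r)/\phi(r)=\sum_{dn=r}h_k(d)/n$. The function $h_k$ is multiplicative, with
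\[
\sum_{j\ge0}h_k(p^j)t^j=\Bigl(1+\frac{1_{p\nmid k}\,t}{p-1}\Bigr)\Bigl(1-\frac tp\Bigr).
\]
Hence $\sum_dh_k(d)=\phi(k)/k$ and
\[
\sum_d|h_k(d)|\log2d\ll\prod_{p\mid k}\Bigl(1+\frac1p\Bigr)\Bigl(1+\sum_{p\mid k}\frac{\log p}p\Bigr)\ll(\log\Lq)^2 .
\]
We conclude by using $\sum_{n<X/d}1/n=\log X+O(\log2d)$, which holds for every $d\ge1$, and $k/\phi(k)\ll\log\Lq$.
\end{proof}

The next lemma says that the transition zone is almost empty.

\begin{lem}\label{flat}
For $Q\Lq^{-3}\le Y\le Q\Lq^3$, we have $\nu(\vp,Y)=D(\vp,Q)+O(\eta\|\vp\|_2^2)$. Moreover \eqref{sizeD} holds.
\end{lem}

\begin{proof}
Write $\vp=\vp'+\vp''$, where $\vp'$ is the part supported on $p\le\sqrt N$. Put $Y_1=Q\Lq^{-3}$ and let $Y\ge Y_1$. By \eqref{LS} applied to $(\vp'_ne(n\beta))$, the arcs \eqref{arcs} with $H\le h<2H$ contribute $\ll(\sqrt N+H^2)\|\vp\|_2^2/(HY)$ to $\nu(\vp',Y)$. Summing over the powers of two $H<N/Y$, we get
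\[
\nu(\vp',Y)\ll(\sqrt N/Y)\|\vp\|_2^2\le\Lq^{-2}\|\vp\|_2^2 .
\]
By Cauchy's inequality, $\nu(\vp,Y)=\nu(\vp'',Y)+O(\|\vp\|_2^2/\Lq)$.

Now let $Y\ge\sqrt{2N}$. The support of $\vp''$ is prime to every $h<N/Y$. If a character modulo $h=kr$ is induced by $\psi\mode k$, the squared modulus of its Gauss sum is $k\mu^2(r)1_{(r,k)=1}$. Parseval's identity on $(\Z/h\Z)^*$ then gives
\[
\sum_{b\mode h}|S(\vp'',b/h+\beta)|^2=\sum_{\substack{kr=h\\ (k,r)=1}}\frac{k\mu^2(r)}{\phi(k)\phi(r)}\sum_{\psi\mode k}|S_\psi(\beta)|^2 .
\]
The conditions on $h$ and $\beta$ in \eqref{arcs} amount to $hY\langle\beta\rangle<1$. Hence
\begin{equation}\label{exact}
\boxed{\ \nu(\vp'',Y)=\sum_{k\ge1}\sum_{\psi\mode k}\int_\R G_k\Bigl(\frac1{kY\langle\beta\rangle}\Bigr)|S_\psi(\beta)|^2d\beta .\ }
\end{equation}
Taking $Y=\sqrt{2N}$ and using the lower bound of Lemma~\ref{Gk}, we find that
\begin{equation}\label{top}
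D(\vp,\sqrt{2N})\le\|\vp\|_2^2 .
\end{equation}
Define
\[
E=\sum_{k\ge1}\sum_{\psi\mode k}\int_{kY_1\langle\beta\rangle<1}|S_\psi(\beta)|^2d\beta .
\]
On this range, the weight in $D(\vp,\sqrt{2N})$ is at least $\log(Y_1/\sqrt{2N})\gg\log(Q^2/N)$. So \eqref{top} gives $E\ll\|\vp\|_2^2/\log(Q^2/N)$. For $Y_1\le Y\le Q\Lq^3$, formula \eqref{exact} and Lemma~\ref{Gk} yield
\[
\nu(\vp'',Y)=D(\vp,Y)+O((\log\Lq)^3E),\qquad |D(\vp,Y)-D(\vp,Q)|\le3E\log\Lq .
\]
This proves the first assertion.

Finally, the weight $t=\log^+(1/(kQ\langle\beta\rangle))$ is at most $\log(N/Q)$. Where it is positive, the corresponding weight in $D(\vp,\sqrt{2N})$ is $t+\log(Q/\sqrt{2N})$. The ratio of the two increases with $t$, so it is at most $\log(N/Q)/\log\sqrt{N/2}$. Thus \eqref{sizeD} follows from \eqref{top}.
\end{proof}

\subsection{Conclusion}\label{concl}
The minimum in Theorem~\ref{resolution} is at most $1/\Lq$ unless $Q\Lq^{-3}<y(\alpha)\le Q\Lq^3$. Consequently
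\[
\frac{B(\vp)}F=\|\vp\|_2^2-\nu(\vp,Q)+O\Bigl(\frac{\|\vp\|_2^2}\Lq+\nu(\vp,Q\Lq^{-3})-\nu(\vp,Q\Lq^3)\Bigr).
\]
Lemmas~\ref{coprime} and~\ref{flat} complete the proof of Theorem~\ref{primes}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{sharp}]
We may enlarge $N$ to $Q^{2-\ve}$, and then $\eta=o(1)$. The first bound follows from $D(\vp,Q)\ge0$. For the second one, apply Theorem~\ref{primes} at $2Q$ and at $Q$, and subtract. Since $D(\vp,2Q)\le D(\vp,Q)$, the difference is at least
\[
\frac9{\pi^2}Q^2\bigl(\|\vp\|_2^2-D(\vp,Q)-o(\|\vp\|_2^2)\bigr).
\]
By \eqref{sizeD}, this is $\gg_\ve Q^2\|\vp\|_2^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{variance}]
Take $N=x$ and $\vp_p=\log p$ for $p\le x$. Then $\|\vp\|_2^2\sim x\log x$ and $\sum_pF_p\vp_p^2\ll Q^2\Lq^2$. The lower bound follows from \eqref{sizeD}. For a large fixed $A$, the Prime Number Theorem gives $S_1(\beta)=\int_0^xe(t\beta)dt+o(x)$ when $|\beta|\le A/x$. Keeping only $k=1$ in \eqref{defD}, we get
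\[
D(\vp,Q)\ge\bigl(1-O(1/A)-o(1)\bigr)\,x\log^+\frac x{AQ}.
\]
The upper bound follows on letting $A$ grow.
\end{proof}

\part{Zeros of Dirichlet $L$-functions}

Throughout this part we use the notation \eqref{param}. We fix a profile $f$ supported in $[-\lambda'/2,\lambda'/2]$ with $\lambda'<\lambda$, and a number $\delta$ with $0<\delta<\min(1/10,(\lambda-\lambda')/4)$. The function $W=f*f$ is even, continuous and supported in $[-\lambda',\lambda']$, with $0\le W\le W(0)$ and $\int W=1$. Asymptotic statements refer to $Q\to\infty$. Implied constants may depend on $\kappa$, $f$ and $\delta$, except that those in $O_f(\cdot)$ depend only on $f$.

\section{A window and the explicit formula}

\subsection{The window}
Fix a real even function $v_0\in C_c^\infty(-1,1)$ with $v_0(0)=1$ such that
\[
\omega_0(z)=\frac1{2\pi}\int v_0(\xi)e^{iz\xi}d\xi
\]
is non-negative on $\R$. A normalized convolution square will do. Then $\int_\R\omega_0=1$ and $|v_0|\le1$. Put
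\[
\Theta=(T\ell)^\delta,\qquad \Delta=\Theta/T\le\ell^\delta,\qquad T_\pm=(1\pm\delta)T,
\]
and define
\begin{equation}\label{defomega}
v_\pm(\xi)=\frac{\sin T_\pm\xi}{\pi\xi}\,v_0\Bigl(\frac\xi\Delta\Bigr),
\qquad
\omega_\pm(z)=\int v_\pm(\xi)e^{iz\xi}d\xi=\int_{-T_\pm}^{T_\pm}\Delta\,\omega_0(\Delta(z-t))\,dt .
\end{equation}
The symbols $v$ and $\omega$ stand for $v_-$ and $\omega_-$.

On the real line we have $0\le\omega_\pm\le1$ and $\int\omega_\pm=2T_\pm$. Since $\Theta\to\infty$, we have $\omega_+(t)=1-o(1)$ for $|t|\le T$. By Plancherel's formula, $\|v\|_2^2\le T/\pi$. The bounds $\omega_0(z)\ll_je^{|\Im z|}(1+|z|)^{-j}$ and $|\xi v_\pm(\xi)|\le1/\pi$ give, for every $j\ge0$,
\begin{align}
\omega_\pm(z)&\ll_je^{\Delta|\Im z|}\bigl(\Theta|\Re z|/T\bigr)^{-j}\qquad\text{when }|\Re z|\ge T_\pm+\delta T,\label{decay}\\
|\omega_\pm'(z)|&\le\Delta e^{\Delta|\Im z|}\qquad\text{for all } z.\label{deriv}
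\end{align}
Fourier inversion also gives $v^{(j)}\ll_jT^{j+1}$.

\subsection{The explicit formula}
Let $\chi\ne1$ be primitive of conductor $q$, with $\chi(-1)=(-1)^{\mathfrak a}$ and $\mathfrak a\in\{0,1\}$. We set
\[
\Gamma_\chi(t)=\log\frac q\pi+\Re\frac{\Gamma'}\Gamma\Bigl(\frac14+\frac{\mathfrak a+it}2\Bigr).
\]
Stirling's formula gives $\Gamma_\chi(t)=\log(q(2+|t|))+O(1)$ and $\Gamma_\chi'(t)\ll1/(1+|t|)$. For $g\in C_c^\infty(\R)$ and $h(z)=\int g(\xi)e^{iz\xi}d\xi$, the explicit formula \cite[\S5.5]{IK} reads
\[
\sum_\rho h(z_\rho)=\frac1{2\pi}\int h(t)\Gamma_\chi(t)dt-\sum_n\frac{\Lambda(n)}{\sqrt n}\bigl(\chi(n)g(\log n)+\overline\chi(n)g(-\log n)\bigr).
\]
The choice $g(\xi)=v(\xi-x)$ gives
\begin{equation}\label{EF}
\boxed{\ Z_\chi(x)=A_\chi(x)-P_\chi(x)-\overline{P_\chi(-x)},\ }
\end{equation}
where
\[
A_\chi(x)=\frac1{2\pi}\int\omega(t)\Gamma_\chi(t)e^{ixt}dt,
\qquad
P_\chi(x)=\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}\,v(\log n-x).
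\]
The symmetry $\rho\mapsto1-\overline\rho$ shows that the multiset of the $z_\rho$ is stable under conjugation. In particular $Z_\chi(-x)=\overline{Z_\chi(x)}$.

\section{Proof of Theorem~\ref{pair}}

Put $N=Q^{2-\delta}$. For $x\le\lambda'\ell$ and large $Q$ we have $x\le\log(Q^2T)-3\delta\ell$. The sum $P_\chi(x)$ is then supported in an interval of length
\[
2e^x\sinh\Delta\le2\Theta e^{x+\Delta}/T\le e^{x+2\delta\ell}/T\le N .
\]
For a family of functions $(H_\chi)$ and an interval $I$, we write
\[
[H]_I=\biggl(\frac1{|\F|}\sum_{\chi\in\F,\ \chi\ne1}\int_I|H_\chi(x)|^2W\Bigl(\frac x\ell\Bigr)\frac{dx}\ell\biggr)^{1/2}.
\]
Let $I_0=[-\delta\ell,\delta\ell]$ and $I_1=[\delta\ell,\infty)$. We have to bound $[Z]_{I_0}^2+2[Z]_{I_1}^2$.

\subsection{The archimedean term}
By Plancherel's formula and \eqref{decay},
\[
\int|A_\chi(x)|^2dx=\frac1{2\pi}\int\omega^2\Gamma_\chi^2\le(1+o(1))\frac{T\ell^2}\pi,
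\]
and
\[
\int x^2|A_\chi(x)|^2dx=\frac1{2\pi}\int|(\omega\Gamma_\chi)'|^2\ll\Delta\ell^2+1 .
\]
It follows that
\begin{equation}\label{arch}
[A]_{I_0}^2\le(W(0)+o(1))M,\qquad[A]_{I_1}^2=o(M).
\end{equation}

\subsection{Small $x$ and prime powers}
We apply \eqref{LS} for each $x$ and then integrate. For $x\in I_0$ only the integers $n\le e^{2\delta\ell}$ occur, so
\begin{equation}\label{smallx}
[P]_{I_0}^2=O_f\Bigl(\frac{\|v\|_2^2}\ell\sum_{n\le e^{2\delta\ell}}\frac{\Lambda(n)^2}n\Bigr)=O_f(\delta^2M).
\end{equation}
Let $P^\flat_\chi$ be the part of $P_\chi$ in which $n$ is prime. The series $\sum\Lambda(n)^2/n$ over the proper prime powers converges, so the same argument gives $[P-P^\flat]_{I_1}^2\ll T/\ell$. Furthermore $P_\chi(-x)=0$ for $x\in I_1$, since $\delta\ell>\Delta$. Combining this with \eqref{EF}, \eqref{arch} and \eqref{smallx}, we obtain
\begin{equation}\label{reduction}
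[Z]_{I_0}^2\le\bigl(W(0)+O_f(\delta)+o(1)\bigr)M,\qquad[Z]_{I_1}\le[P^\flat]_{I_1}+o(\sqrt M).
\end{equation}

\subsection{The primes}
Define
\[
m(x)=\sum_p\frac{\log p}p\,v(\log p-x)^2 .
\]

\begin{lem}\label{key}
Uniformly for $\delta\ell\le x\le\lambda'\ell$,
\[
\frac1{|\F|}\sum_{\chi\in\F}|P^\flat_\chi(x)|^2\le(1+o(1))\,x\,m(x)-\bigl(x-\ell-2\delta\ell\bigr)_+\bigl(2m(x)-\|v\|_2^2-o(1)\bigr).
\]
\end{lem}

\begin{proof}
Put $U(t)=t^{-1/2}v(\log t-x)$ for $t>0$, and $U(t)=0$ otherwise. Let $\vp_p=U(p)\log p$. Then $\|\vp\|_2^2=(x+O(\Delta))m(x)$, and Theorem~\ref{primes} bounds the left-hand side by
\[
(1+o(1))\,x\,m(x)-D(\vp,Q).
\]
This proves the lemma when $x\le\ell+2\delta\ell$.

Assume now that $x>\ell+2\delta\ell$. All primes in the support of $\vp$ exceed $Q>\sqrt N$, so $S_1(\beta)=S(\vp,\beta)$. The number $\beta_0=Te^{2\delta\ell-x}$ lies between $1/N$ and $1/Q$. Keeping only $k=1$ and $|\beta|\le\beta_0$ in \eqref{defD}, we get
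\begin{equation}\label{principal}
D(\vp,Q)\ge(x-\ell-2\delta\ell)\,\mathcal I,\qquad\mathcal I=\int_{-\beta_0}^{\beta_0}|S(\vp,\beta)|^2d\beta .
\end{equation}
To bound $\mathcal I$ from below, we test $S(\vp,\cdot)$ against $\hat U$. Fourier inversion gives
\[
m(x)=\sum_p\vp_pU(p)=\int_\R S(\vp,\beta)\hat U(\beta)d\beta .
\]
We have $U^{(j)}(t)\ll_jT^{j+1}t^{-j-1/2}$, and $U$ is supported on $t\ge e^{x-\Delta}$. For $j\ge2$ it follows that
\[
\int_{|\beta|>\beta_0}|\hat U(\beta)|d\beta\ll_j\beta_0^{1-j}\|U^{(j)}\|_1\ll_j\beta_0Te^{x/2}\,e^{-j(2\delta\ell-\Delta)} .
\]
Both $\beta_0Te^{x/2}$ and $|S(\vp,\beta)|$ are at most $e^{O(\ell)}$. With $j$ large, the range $|\beta|>\beta_0$ therefore contributes $o(1)$ to $m(x)$. Since $\|\hat U\|_2=\|U\|_2=\|v\|_2$, we deduce that
\[
2m(x)\le\mathcal I+\|v\|_2^2+o(1).
\]
Inserting this in \eqref{principal} proves the lemma.
\end{proof}

The bound of Lemma~\ref{key} is affine in $m(x)$, so we only need $m$ on average. For any fixed Riemann integrable $\Psi$ with compact support in $(0,\infty)$, we have
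\begin{equation}\label{mertens}
\int\Psi\Bigl(\frac x\ell\Bigr)m(x)\frac{dx}\ell=\|v\|_2^2\Bigl(\int\Psi+o(1)\Bigr).
\end{equation}
When $\Psi$ is the indicator function of an interval, this follows from Mertens' estimate $\sum_{p\le X}(\log p)/p=\log X+O(1)$ and from $\Delta=o(\ell)$. The general case follows by squeezing $\Psi$ between step functions, since $m\ge0$.

We integrate Lemma~\ref{key} with the help of \eqref{mertens}. As $u-(u-1-2\delta)_+\le\min(u,1)+2\delta$ and $\ell\|v\|_2^2\le M$, we find that
\[
[P^\flat]_{I_1}^2\le M\Bigl(\int_0^\infty\min(u,1)W(u)du+\delta+o(1)\Bigr).
\]
Together with \eqref{reduction}, this proves Theorem~\ref{pair}. \qed

\section{Localizing the zeros}

\subsection{Regular characters}
We call $\chi\in\F$ \emph{regular} if $\chi\ne1$ and every non-trivial zero of $L(s,\chi)$ satisfies
\begin{equation}\label{regular}
Q^{|\beta-1/2|}\le\bigl(\Lq(2+|\gamma|)\bigr)^{20}.
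\end{equation}
Let $\F_0$ be the set of regular characters.

\begin{lem}\label{density}
We have $|\F\setminus\F_0|\ll Q^2\Lq^{-11}$.
\end{lem}

\begin{proof}
Let $\Nz(\sigma,H,\chi)$ count the zeros with $\beta\ge\sigma$ and $|\gamma|\le H$. Montgomery's density theorem \cite[Theorem 12.2]{Mont71} states that, for $1/2\le\sigma\le4/5$ and $H\ge2$,
\[
\sum_{\chi\in\F}\Nz(\sigma,H,\chi)\ll(Q^2H)^{3(1-\sigma)/(2-\sigma)}(\log QH)^9 .
\]
The right-hand side is $\ll Q^{2-2(\sigma-1/2)}H(\Lq H)^9$. By monotonicity in $\sigma$, the sum is $\ll Q^{2-(\sigma-1/2)}H(\Lq H)^9$ for all $\sigma\in[1/2,1]$.

Suppose that \eqref{regular} fails for some zero. By symmetry we may assume that $\beta>1/2$. Let $H\ge2$ be the power of two with $H\le2+|\gamma|<2H$. Then $Q^{\beta-1/2}>(\Lq H)^{20}$, and the number of such zeros in the whole family is $\ll Q^2\Lq^{-11}H^{-10}$. We sum over $H$.
\end{proof}

We use the classical bound $\Nz(H,\chi)\ll H\log(QH)$ for $H\ge1$, see \cite[Theorem 5.8]{IK}.

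\begin{lem}\label{tail}
Uniformly for $\chi\in\F_0$,
\[
\sum_{|\gamma|>T_\pm+\delta T}|\omega_\pm(z_\rho)|\,e^{2\ell|\Im z_\rho|}=o(1).
\]
\end{lem}

\begin{proof}
Put $c=20(2+\kappa)$. For large $Q$, condition \eqref{regular} gives $e^{\ell|\Im z_\rho|}\le(\Lq(2+|\gamma|))^c$. We also have $\Delta\le\ell$ and $T_\pm+\delta T\ge T$. By \eqref{decay}, for $n\ge0$ the relevant zeros with $2^nT<|\gamma|\le2^{n+1}T$ contribute
\[
\ll_j(2^nT\ell)^{3c+2}(2^n\Theta)^{-j}.
\]
Since $\Theta=(T\ell)^\delta$, it suffices to take $j>(3c+3)/\delta$ and to sum over $n$.
\end{proof}

\subsection{Counting the zeros}

\begin{lem}\label{count}
We have
\[
\sum_{\chi\in\F_0}\sum_\rho\omega_\pm(z_\rho)=(1\pm\delta+o(1))|\F|M,
\qquad
\sum_{\chi\in\F}\Nz(T,\chi)\le(1+\delta+o(1))|\F|M .
\]
\end{lem}

\begin{proof}
We use \eqref{EF} at $x=0$, which holds for $\omega_+$ as well. The archimedean term is $\frac{T_\pm}\pi(\log(qT)+O(1))$. By Lemma~\ref{density}, its sum over $\F_0$ is $(1\pm\delta+o(1))|\F|M$. The sum over prime powers is supported on $n\le e^\Delta\le Q$. By \eqref{LS}, its mean square over $\F$ is
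\[
\ll\sum_{2\le n\le Q}\frac{\Lambda(n)^2}{n\log^2n}\ll\log\Lq=o(M^2).
\]
This proves the first assertion.

Let $\chi\in\F_0$ and $|\gamma|\le2T$. By \eqref{regular},
\[
\Delta|\Im z_\rho|\ll(T\ell)^{\delta-1}\log(T\ell)=o(1).
\]
Hence \eqref{deriv} gives $\omega_+(z_\rho)=\omega_+(\gamma)+o(1)$. There are $O(M)$ such zeros, and Lemma~\ref{tail} disposes of the others. As $\omega_+\ge0$ on $\R$ and $\omega_+=1-o(1)$ on $[-T,T]$, we get
\[
\Nz(T,\chi)\le\sum_\rho\omega_+(z_\rho)+o(M).
\]
By Lemma~\ref{density}, the characters outside $\F_0$ have in total $o(|\F|M)$ zeros of height at most $T$. The second assertion follows.
\end{proof}

\section{Deducing Theorems~\ref{general} and~\ref{main}}

\subsection{The rank--trace inequality}
The next lemma is from \cite{AF}. We include a short proof, in the spirit of \cite{Lamzouri}.

\begin{lem}\label{rank}
Let $P$ and $H$ be self-adjoint operators of finite rank on a Hilbert space. Assume that $P\ge0$, that the rank and the trace of $P$ are at most $s$, and that $H$ has at most $b$ positive eigenvalues, counted with multiplicity. Then
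\[
\|P+H\|_{\mathrm{HS}}^2\ge4\tr(P+H)-3s-4b .
\]
\end{lem}

\begin{proof}
Write $H=H_+-H_-$ with $H_\pm\ge0$ and $H_+H_-=0$. Let $\Pi_1$ be the orthogonal projection onto the range of $H_+$. Let $\Pi_2$ be the orthogonal projection onto the sum of the ranges of $H_+$ and $P$. The operator $X=\Pi_1+\Pi_2$ satisfies $\Pi_2\le X\le2$ and $\|X\|_{\mathrm{HS}}^2\le4b+s$. Moreover $\tr(PX)\ge\tr P$ and $\tr(HX)\ge2\tr H_+-2\tr H_-=2\tr H$. Therefore
\[
\|P+H\|_{\mathrm{HS}}^2\ge2\tr((P+H)X)-\|X\|_{\mathrm{HS}}^2\ge4\tr(P+H)-2\tr P-4b-s .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{general}}
The quantity $J(f)$ varies continuously when $f$ is dilated. We may thus assume that $f$ is supported in $[-\lambda'/2,\lambda'/2]$ with $\lambda'<\lambda$, as we have done throughout this part.

For $z\in\mathbb C$, let $e_z(u)=\sqrt{f(u)}\,e^{i\ell zu}\in L^2(\R)$, and let $R_z$ be the operator $\xi\mapsto\langle\xi,e_{\overline z}\rangle e_z$. It has trace $\int f=1$ and adjoint $R_{\overline z}$. Its trace norm is at most $e^{2\ell|\Im z|}$, because $f$ is supported in $[-1,1]$. When $z$ is real, $R_z$ is an orthogonal projection of rank one. For $\chi\in\F_0$ we define
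\[
\mathcal G_\chi=\sum_\rho\omega(z_\rho)R_{z_\rho},\qquad\mathcal G_\chi^0=\sum_{|\gamma|\le T}\omega(z_\rho)R_{z_\rho}.
\]
Both operators are self-adjoint. By Lemma~\ref{tail}, their difference has trace norm $o(1)$. The kernel of $\mathcal G_\chi$ is $\sqrt{f(u)f(u')}\,Z_\chi(\ell(u-u'))$, so
\[
\|\mathcal G_\chi\|_{\mathrm{HS}}^2=\int|Z_\chi(u\ell)|^2W(u)du .
\]
Note that $W(0)+\int\min(|u|,1)W(u)du=1+J(f)$. The terms in Theorem~\ref{pair} are non-negative, so we may restrict that sum to $\F_0$. With Lemma~\ref{count}, this gives
\begin{equation}\label{moments}
\boxed{\begin{aligned}
\sum_{\chi\in\F_0}\tr\mathcal G^0_\chi&=(1-\delta+o(1))|\F|M,\\
\sum_{\chi\in\F_0}\|\mathcal G^0_\chi\|_{\mathrm{HS}}^2&\le\bigl(1+J(f)+O_f(\delta)+o(1)\bigr)|\F|M .
\end{aligned}}
\end{equation}

Fix $\chi\in\F_0$ and write $\mathcal G_\chi^0=P+H$, where $P$ collects the $s=\Nz_0^s(T,\chi)$ simple zeros on the critical line. Since $0\le\omega\le1$ on $\R$, we have $P\ge0$, and the rank and the trace of $P$ are at most $s$.

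We split the remaining points $z_\rho$ with $|\gamma|\le T$ into groups. Each group is either one multiple real point $z$ or one pair $\{z,\overline z\}$ of non-real points, taken with multiplicity. Let $b$ be the number of groups. Each of them holds at least two zeros, so
\begin{equation}\label{groups}
s+2b\le\Nz(T,\chi),\qquad s+b\le\Nz_d(T,\chi).
\end{equation}
The contribution of a group to $\langle H\xi,\xi\rangle$ vanishes when $\langle\xi,e_z\rangle=0$. Hence this form vanishes on a subspace of codimension at most $b$, and $H$ has at most $b$ positive eigenvalues.

We have $3s+4b=s+2(s+2b)=2(s+b)+(s+2b)$. Lemma~\ref{rank} and \eqref{groups} therefore give
\begin{align*}
\Nz_0^s(T,\chi)&\ge4\tr\mathcal G_\chi^0-\|\mathcal G_\chi^0\|_{\mathrm{HS}}^2-2\Nz(T,\chi),\\
2\Nz_d(T,\chi)&\ge4\tr\mathcal G_\chi^0-\|\mathcal G_\chi^0\|_{\mathrm{HS}}^2-\Nz(T,\chi).
\end{align*}
We sum over $\chi\in\F_0$ and use \eqref{moments} and Lemma~\ref{count}. This yields
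\begin{align*}
\sum_{\chi\in\F}\Nz_0^s(T,\chi)&\ge\bigl(1-J(f)-O_f(\delta)-o(1)\bigr)|\F|M,\\
\sum_{\chi\in\F}\Nz_d(T,\chi)&\ge\bigl(1-\tfrac12J(f)-O_f(\delta)-o(1)\bigr)|\F|M .
\end{align*}
We divide by $\sum_\chi\Nz(T,\chi)\le(1+\delta+o(1))|\F|M$ and let $\delta$ tend to $0$. The two inequalities of the theorem follow.

For the last assertion, take $f=1/\lambda$ on $[-\lambda/2,\lambda/2]$. Since $\lambda>1$, we find that
\[
J(f)=\frac1\lambda-\frac1{\lambda^2}\int_{-1}^1(1-|u|)(\lambda-|u|)du=\frac1{3\lambda^2}.\qquad\qed
\]

\subsection{Proof of Theorem~\ref{main}}
Here $\kappa=0$ and $\lambda=2$. The constant profile already gives $11/12$. To reach the constant of \cite{Sono16}, we take
\[
f(u)=\frac{\cos(|u|-\frac12)}{4\sin\frac12}-\frac{\sin\bigl(\sqrt3(|u|-\frac12)\bigr)}{4\sqrt3\cos\frac{\sqrt3}2}\qquad(|u|\le1),
\]
and $f(u)=0$ for $|u|>1$. The first term exceeds $0.45$ and the second is smaller than $0.23$ in absolute value. We also have $\int f=1$, so $f$ is a profile.

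Put $h(u)=f(u)-\int(1-|u-u'|)_+f(u')du'$, so that $J(f)=\int fh$. For $0<u<1$, substitution shows that
\[
h''(u)=f''(u)+2f(u)-f(1-u)=0 .
\]
The integral in the definition of $h$ is an even $C^1$ function of $u$, so $h'(0^+)=f'(0^+)=\frac14-\frac14=0$. Hence $h$ is constant on $[-1,1]$, and
\[
J(f)=h(0)=f(0)-2\int_0^1(1-u)f(u)du=\frac14\cot\frac12-\frac1{12\sqrt3}\tan\frac{\sqrt3}2-\frac13=1-C_0 .
\]
Theorem~\ref{general} concludes the proof. \qed

\end{document}
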